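\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{ques}[thm]{Question}
\newtheorem{rmk}[thm]{Remark}
\newenvironment{restate}[1]
{\begin{trivlist}\item[\hskip\labelsep{\bfseries #1.}]\itshape}{\end{trivlist}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\rel}{\mathrm{rel}}

\title{The topological Thom problem, lens spaces, and instantons of zero energy}
\author{Claude}
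\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{quotation}\small
We prove that the minimal genus of a locally flat surface of degree $d\ge2$ in $\CP^2$ is $\lfloor d^2/4\rfloor-1$. This was previously known when $d$ is even or a prime power. The lower bound comes from instantons of zero energy, which are flat and can therefore be counted without a smooth structure. The same count shows that topologically homology cobordant lens spaces are homeomorphic, and it extends the Casson--Gordon inequality to characters of arbitrary order.
\end{quotation}

\section{Introduction}

The \emph{topological genus} $g_N(x)$ of a class $x\in H_2(N;\Z)$ in a closed oriented $4$--manifold $N$ is the least genus of a connected, oriented, locally flat surface representing $x$. The basic case is the class of degree $d>0$ in $\CP^2$. For smooth surfaces the minimum is $(d-1)(d-2)/2$, by Kronheimer and Mrowka's solution of the Thom conjecture~\cite{KM94}. Rudolph~\cite{Rudolph} discovered that locally flat surfaces can do better.

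Lee and Wilczy\'nski~\cite{LW} determined what can be achieved by \emph{simple} surfaces, those whose complement has abelian fundamental group. They proved that if $N$ is simply connected, $x\neq0$ has divisibility $d$, and $g>0$, then $x$ is represented by a simple locally flat surface of genus $g$ if and only if
\begin{equation}\label{eq:LW}
b_2(N)+2g\ \ge\ \Bigl|\,\sigma(N)-\frac{2j(d-j)}{d^2}\,x\cdot x\,\Bigr|
\qquad\text{for all }0\le j<d.
\end{equation}
Their theorem suggests the following locally flat counterpart of the Thom conjecture.

\begin{conj}\label{conj:thom}
For every $d\ge2$, the topological genus of the class of degree $d$ in $\CP^2$ is $\lfloor d^2/4\rfloor-1$.
\end{conj}

The difficulty is the lower bound for surfaces that are not simple. The method of Rochlin~\cite{Rochlin} and Hsiang--Szczarba~\cite{HS} gives \eqref{eq:LW} for arbitrary surfaces, but only when $e^{2\pi ij/d}$ has prime power order. This proves Conjecture~\ref{conj:thom} when $d$ is even or a prime power. As far as we know, every other degree has remained open. For $d=15$, for instance, these results place the genus between $53$ and $55$.

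Our approach starts from an idea in the work of Imori, Park, and Taniguchi on unknotting numbers~\cite{IPT}, which builds on~\cite{KM93,DISST}. They study singular instantons on a negative definite pair whose minimal reducible has zero energy. When their Chern--Simons inequality is an equality, no energy is available. The instantons are then flat, so they are representations of the fundamental group of the surface complement with prescribed meridional holonomy. Representations make sense without a smooth structure. We show that they can also be \emph{counted} as instantons without one, and obtain the following.

\begin{thm}\label{thm:genus}
Let $N$ be a closed connected oriented topological $4$--manifold with $H_1(N;\Z)=0$ and $b^+(N)=1$. If $x\in H_2(N;\Z)$ has divisibility $d$ and $x\cdot x>0$, then
\[
g_N(x)\ \ge\ \Bigl\lfloor \frac{d^2}{4}\Bigr\rfloor\frac{x\cdot x}{d^2}-1 .
\]
Equality holds if $N$ is simply connected and the right-hand side is positive. In particular, Conjecture~\ref{conj:thom} is true.
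\end{thm}

The theorem applies to other familiar manifolds as well. For example, a class $(a,b)$ in $S^2\times S^2$ with $ab\ne0$ and $d=\gcd(a,b)\ge2$ has topological genus $2|ab|\lfloor d^2/4\rfloor/d^2-1$.

It is worth explaining where prime powers enter the classical argument. Let $V$ be the exterior of the surface and $\chi$ a nontrivial character of $H_1(V)=\Z/d$. Inequality \eqref{eq:LW} compares the twisted signature of $V$ with its Euler characteristic, and it is immediate if $H^1(V;\C_\chi)=0$. Smith theory gives this vanishing when $\chi$ has prime power order. We do not try to prove vanishing for other orders. We show instead that a failure of the inequality would produce a compact moduli space of flat connections with exactly one singular point, of a kind that cannot occur alone.

The same restriction to prime powers appears in a well-known problem about $3$--manifolds. A \emph{topological homology cobordism} from $Y_0$ to $Y_1$ is a compact oriented topological $4$--manifold $W$ with $\partial W=-Y_0\sqcup Y_1$ and $H_*(W,Y_i;\Z)=0$.

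\begin{ques}\label{ques:lens}
Must topologically homology cobordant lens spaces be homeomorphic?
\end{ques}

Gilmer and Livingston~\cite{GL} showed that the answer is yes for lens spaces of prime power order; see~\cite{CR} for the high-dimensional problem. For smooth cobordisms, the restriction on the order was removed using gauge theory by Fintushel--Stern~\cite{FS}, Mati\'c~\cite{Matic}, and Ruberman~\cite{Ruberman}. We answer the topological question in general.

\begin{thm}\label{thm:lens}
Two oriented lens spaces are topologically homology cobordant if and only if they are orientation-preservingly homeomorphic.
\end{thm}

This settles the embedding problem for a sum of two lens spaces, which was the motivation in~\cite{GL}.

\begin{cor}\label{cor:embed}
Let $L$ and $L'$ be lens spaces other than $S^3$. Then $L\mathbin{\#}L'$ has a locally flat embedding in $S^4$ if and only if $L'\cong-L$ and $H_1(L)$ has odd order.
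\end{cor}

Our last application concerns the invariant $\sigma(Y,\chi)$ of Casson and Gordon~\cite{CG78,CG86}. For characters of prime power order, the next inequality is classical.

\begin{thm}\label{thm:CG}
Let $V$ be a compact topological $4$--manifold with the $\Z/2$--homology of a point, and let $Y=\partial V$. For every character $\chi$ of $H_1(Y)$ that extends to $H_1(V)$,
\[
|\sigma(Y,\chi)|\le 1+\dim H^1(Y;\C_\chi).
\]
\end{thm}

Suppose that a two-bridge knot with double branched cover $L(m^2,q)$ is topologically slice. Then Theorem~\ref{thm:CG} gives $|\sigma(L(m^2,q),\chi)|\le1$ whenever $\chi^m=1$. This is the full condition that Casson and Gordon~\cite{CG86} obtained for \emph{ribbon} knots. It is strictly stronger than its prime power part; see~\cite{Miller}.

The closest antecedent of our proof is the smooth argument of~\cite{FS,Matic,Ruberman}, which applies Donaldson's cobordism argument~\cite{Donaldson} to a flat reducible connection. What is new here is a finite-dimensional substitute for the anti-self-duality equation, built from Poincar\'e duality alone. Its two ingredients are that obstructions to flatness are isotropic, and that one may discard half of the obstruction space. Both have counterparts in the work of Borisov--Joyce~\cite{BJ} and Oh--Thomas~\cite{OT} on Calabi--Yau fourfolds. We use no analytic results from gauge theory.

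\begin{rmk}
The hypothesis $b^+(N)=1$ makes the exterior of the surface negative semidefinite, and our proof needs this. We do not know whether \eqref{eq:LW} holds for all surfaces when $b^+(N)>1$ and $x\cdot x>0$.
\end{rmk}

\section{Almost flat connections on a simplicial complex}

Let $V$ be a compact connected oriented topological $4$--manifold with nonempty boundary. Compact manifolds have the homotopy type of finite complexes~\cite{West}. Using a mapping cylinder, we can therefore choose a finite simplicial pair $(X,Y)$ homotopy equivalent to $(V,\partial V)$. Its dimension may exceed four. Order the vertices, and fix a simplicial $4$--chain $[X]$, with boundary in $Y$, that represents the fundamental class.

A \emph{connection} $U$ assigns to each oriented edge $ij$ of $X$ a matrix $U_{ij}\in U(2)$, with $U_{ji}=U_{ij}^{-1}$. A \emph{gauge transformation} assigns $g_i\in U(2)$ to each vertex and acts by $U_{ij}\mapsto g_iU_{ij}g_j^{-1}$. For a triangle $i<j<k$, put
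\[
P_{ijk}=U_{ij}U_{jk}U_{ki},\qquad F(U)_{ijk}=\tfrac12\bigl(P_{ijk}-P_{ijk}^{*}\bigr)\in\g:=\mathfrak u(2).
\]
The connection is \emph{flat} if every $P_{ijk}$ equals $1$. We only consider connections close to flat ones. For these, $P_{ijk}=1+F_{ijk}+O(|F|^2)$, so flatness is equivalent to $F=0$.

A $k$--cochain assigns an element of $\g$ to each simplex $i_0<\dots<i_k$, and gauge transformations act on it by $\Ad(g_{i_0})$. We use the inner product on cochains induced by $\langle\xi,\xi'\rangle=-\operatorname{tr}(\xi\xi')$. Define
\begin{align*}
(d_Uc)_{i_0\dots i_{k+1}}&=\Ad(U_{i_0i_1})\,c_{i_1\dots i_{k+1}}+\sum_{r\ge1}(-1)^r c_{i_0\dots\widehat{i_r}\dots i_{k+1}},\\
(c\cup c')_{i_0\dots i_{k+l}}&=\bigl\langle c_{i_0\dots i_k},\ \Ad(U_{i_0i_k})\,c'_{i_k\dots i_{k+l}}\bigr\rangle .
\end{align*}
Write $C^k$ for the space of $k$--cochains that vanish on $Y$, and define a symmetric form on $C^2$ by
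\[
q_U(c,c')=\tfrac12\,(c\cup c'+c'\cup c)[X].
\]
These constructions are gauge equivariant. If $U$ is flat on $Y$, then $F(U)\in C^2$. If $\rho$ is flat on all of $X$, then $(C^*,d_\rho)$ computes $H^*(V,\partial V;\g_\rho)$, and $q_\rho$ induces the intersection form on $H^2$.

On a smooth manifold, the Chern--Weil integral $\int\operatorname{tr}(F\wedge F)$ is determined by the Chern--Simons invariant of the boundary. Thus it vanishes near a flat connection as long as the boundary value stays flat. The next proposition is the version of this fact that we need.

\begin{prp}\label{prp:energy}
Let $\rho$ be a flat connection and let $\varepsilon>0$. Every connection $U$ that is flat on $Y$ and sufficiently close to $\rho$ satisfies
\[
\bigl|q_U\bigl(F(U),F(U)\bigr)\bigr|\le\varepsilon\,|F(U)|^2 .
\]
\end{prp}

\begin{proof}
We use three estimates. First, on a tetrahedron we have $(U_{01}P_{123}U_{10})P_{013}=P_{012}P_{023}$, which gives the Bianchi identity
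\begin{equation}\label{eq:bianchi}
d_UF=O(|F|^2).
\end{equation}
Second, along a path of connections put $a_{ij}=\dot U_{ij}U_{ij}^{-1}$. Then $\dot P_{ijk}=(a_{ij}+\Ad(U_{ij})a_{jk})P_{ijk}-P_{ijk}a_{ik}$, so
\begin{equation}\label{eq:variation}
\dot F=d_Ua+O(|a|\,|F|).
\end{equation}
Third, on a simplex with first vertex $0$, the connection $U$ differs by $O(|F|)$ from the flat connection $U_{i0}U_{0j}$, where $U_{00}=1$. The Leibniz rule is exact for flat connections. Hence, if $c$ has degree $k$ and $\delta$ is the ordinary coboundary,
\begin{equation}\label{eq:leibniz}
\delta(c\cup c')=d_Uc\cup c'+(-1)^kc\cup d_Uc'+O(|F|\,|c|\,|c'|).
\end{equation}

Suppose the proposition fails. The connections that are flat on $Y$ form a real algebraic set, and $\rho$ lies in the closure of the subset defined by the polynomial inequality $q_U(F,F)^2>\varepsilon^2|F|^4$. By the curve selection lemma~\cite[Lemma~3.1]{Milnor}, there is a real analytic arc $U(s)$ with $U(0)=\rho$ that lies in this subset for small $s>0$. Along the arc, $|F|$ is comparable to $s^k$ for some $k\ge1$, and $a$ is bounded.

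The cochains $a\cup F$ and $F\cup a$ vanish on $Y$, so their coboundaries vanish on $[X]$. By \eqref{eq:bianchi} and \eqref{eq:leibniz}, both $(d_Ua\cup F)[X]$ and $(F\cup d_Ua)[X]$ are therefore $O(|F|^2)$. Differentiating the factors of $U$ inside the cup product also contributes $O(|F|^2)$. So \eqref{eq:variation} gives
\[
\frac{d}{ds}\,q_U(F,F)=O(|F|^2)=O(s^{2k}).
\]
Integrating, we find $q_U(F,F)=O(s^{2k+1})$. This contradicts $|q_U(F,F)|>\varepsilon|F|^2$ for small $s>0$.
\end{proof}

We next construct a substitute for the bundle of anti-self-dual forms. Some dimension counts are needed first. Consider an orthogonal local system of rank $r$ on $X$. Let $h^k$, $h^k_{\rel}$, and $h^k_Y$ be the dimensions of its cohomology on $X$, $(X,Y)$, and $Y$. Let $b^\pm$ be the positive and negative indices of its intersection form, and let $e$ be the Euler characteristic of $V$. We have $h^0_{\rel}=0$, and duality gives $h^k_{\rel}=h^{4-k}$. Hence
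\begin{equation}\label{eq:euler}
h^2_{\rel}-h^1_{\rel}=re+h^1-h^0 .
\end{equation}
The radical of the intersection form is the kernel of $H^2(X,Y)\to H^2(X)$. Taking the alternating sum of dimensions in the exact sequence of the pair, up to this map, and using \eqref{eq:euler}, we get
\begin{equation}\label{eq:rank}
b^++b^-=re+2(h^1-h^0)+h^0_Y-h^1_Y .
\end{equation}
The same formulas hold for unitary local systems, with complex dimensions throughout.

\begin{prp}\label{prp:asd}
Let $\mathcal A$ be a compact manifold of connections, all flat on $Y$, that is invariant under a closed group $\mathcal G$ of gauge transformations. Suppose that the dimensions of $H^0(Y;\g_U)$ and $H^1(Y;\g_U)$ are independent of $U\in\mathcal A$. Let $R\subset\mathcal A$ be the set of flat connections. Over an invariant neighborhood of $R$ there is a smooth $\mathcal G$--invariant subbundle $\Lambda^-$ of the trivial bundle with fiber $C^2$, with the following properties.
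\begin{itemize}
\item[(a)] $F(U)\in\Lambda^-_U$ if and only if $U$ is flat.
\item[(b)] For $\rho\in R$, the form $q_\rho$ is negative definite on the cocycles in $\Lambda^-_\rho$.
\item[(c)] For $\rho\in R$, an orthogonal splitting of $\g$ preserved by all $\Ad(\rho_{ij})$ induces a splitting of $\Lambda^-_\rho$. In each summand, $\Lambda^-_\rho$ has codimension $\dim Z^2-b^-$, where $Z^2$ is the space of relative $2$--cocycles of that summand.
\end{itemize}
\end{prp}

\begin{proof}
Define a symmetric form on $C^2\oplus C^3$ by
\[
B_U\bigl((c,b),(c',b')\bigr)=q_U(c,c')+\langle d_Uc,b'\rangle+\langle d_Uc',b\rangle .
\]
Let $\rho\in R$, and write $d$ for $d_\rho\colon C^2\to C^3$. The restriction of $B_\rho$ to $(Z^2)^\perp\oplus\operatorname{im}d$ is nondegenerate, and it vanishes on the half-dimensional subspace $\operatorname{im}d$. The $B_\rho$--orthogonal complement of this subspace $(Z^2)^\perp\oplus\operatorname{im}d$ is isometric to the sum of $(Z^2,q_\rho)$ and a zero form. So the positive and negative indices of $B_\rho$ are
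\begin{equation}\label{eq:indices}
\rk d+b^+\qquad\text{and}\qquad \rk d+b^- .
\end{equation}

The individual terms here can jump as $\rho$ varies, but the rank of $B_\rho$ cannot. Indeed,
\[
\rk d=\sum_{k\ge3}(-1)^{k-3}\bigl(\dim C^k-h^k_{\rel}\bigr)=\text{constant}-(h^1-h^0).
\]
By \eqref{eq:rank} and the hypothesis on $Y$, the sum $2\rk d+b^++b^-$ is constant on $R$.

Since $R$ is compact, there is $\kappa>0$ such that every nonzero eigenvalue of every $B_\rho$ has absolute value at least $2\kappa$. For $U$ near $R$, the number $-\kappa$ is not an eigenvalue of $B_U$. The eigenspaces with eigenvalue less than $-\kappa$ therefore span a smooth invariant subbundle of $C^2\oplus C^3$. This subbundle projects injectively to $C^2$, because $B_U$ vanishes on $0\oplus C^3$. Let $\Lambda^-$ be its image.

If $c\in\Lambda_U^-$, then there is $b\in C^3$ with $q_U(c,c)+2\langle d_Uc,b\rangle\le-\kappa(|c|^2+|b|^2)$. Consequently
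\begin{equation}\label{eq:negative}
q_U(c,c)\le-\kappa|c|^2+\kappa^{-1}|d_Uc|^2 .
\end{equation}
This proves (b). If $F(U)\in\Lambda^-_U$, then \eqref{eq:negative} and \eqref{eq:bianchi} give $q_U(F,F)\le-\kappa|F|^2+O(|F|^4)$. After shrinking the neighborhood, Proposition~\ref{prp:energy} with $\varepsilon=\kappa/2$ forces $F=0$. This proves (a). Finally, a splitting as in (c) makes $B_\rho$ block diagonal. Applying \eqref{eq:indices} to each block gives the codimension.
\end{proof}

\section{Constraint from instantons of zero energy}

For a character $\chi\colon H_1(V)\to U(1)$, let $\sigma_\chi(V)$ be the signature of the Hermitian intersection form on $H^2(V,\partial V;\C_\chi)$. All of our applications follow from the next theorem.

\begin{thm}\label{thm:main}
Let $V$ be a compact connected oriented topological $4$--manifold with nonempty boundary and with $b_1(V)=b^+(V)=0$. Let $\chi$ be a character of $H_1(V)$. Assume the following.
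\begin{itemize}
\item[(i)] For every component of $\partial V$, the torsion subgroup of its first homology has the same image $G\subset H_1(V)$. The index of $G$ is odd, and $\chi|_G$ is nontrivial.
\item[(ii)] The number $\eta=\dim H^1(\partial V;\C_\psi)$ is the same for all characters $\psi$ of $H_1(\partial V)$ that agree with $\chi$ on the torsion subgroup.
\end{itemize}
Then there is a character $\chi'$ of $H_1(V)$ with $\chi'|_G=\chi|_G$ such that
\[
e(V)+\sigma_{\chi'}(V)+\eta\ \ge\ 0 .
\]
\end{thm}

To set up the moduli problem, let $T\subset U(2)$ be the diagonal torus, with Lie algebra $\ft$. Consider the flat $T$--valued connections on $Y$ whose holonomy $(\psi_1,\psi_2)$ restricts to $(\chi,1)$ on the torsion of $H_1(Y)$. They form a coset $\mathcal T$ of a closed subgroup in the group of all $T$--valued connections on $Y$. The tangent space of $\mathcal T$ is the space of $\ft$--valued $1$--cocycles on $Y$.

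Let $\mathcal A$ be the closed manifold of connections on $X$ whose restriction to $Y$ lies in $\mathcal T$. Let $\mathcal G$ be the group of gauge transformations that take values in $T$ on $Y$. For $U\in\mathcal A$, the local system $\g_U$ on $Y$ is $\ft\oplus\C_{\psi_1\bar\psi_2}$. The character $\psi_1\bar\psi_2$ is nontrivial on each component of $Y$ by (i), and its first cohomology has dimension $\eta$ by (ii). So Proposition~\ref{prp:asd} applies.

Fix a vertex $v\in Y$. Since $X$ is connected, the subgroup $\mathcal G_0=\{g\in\mathcal G: g_v=1\}$ acts freely on $\mathcal A$. Thus $\mathcal B=\mathcal A/\mathcal G_0$ is a closed manifold. The constant gauge transformations $\diag(t,1)$ define an action of $S^1$ on $\mathcal B$. Over an invariant open neighborhood $\mathcal U$ of $R/\mathcal G_0$, we obtain an $S^1$--equivariant vector bundle and section
\[
\mathcal E=C^2/\Lambda^-,\qquad s(U)=F(U)\bmod\Lambda^-_U .
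\]
The equation $s=0$ plays the role of $F^+=0$. By Proposition~\ref{prp:asd}(a), its zero set is the compact set $R/\mathcal G_0$.

\begin{lem}\label{lem:fixed}
The circle acts freely on $\mathcal B$ away from its fixed set. The fixed zeros of $s$ are represented by $T$--valued flat connections. They correspond bijectively to pairs $(\alpha,\beta)$ of characters of $H_1(V)$ with $\alpha|_G=\chi|_G$ and $\beta|_G=1$. In particular, their number is odd.
\end{lem}

\begin{proof}
Suppose that $t\ne1$ fixes $[U]$. Then $U$ is preserved by some $g\in\mathcal G$ with $g_v=\diag(t,1)$. The eigenspaces of $g$ split $U$ into two parallel line bundles. On each component of $Y$, the transformation $g$ is constant, equal to $\diag(t,1)$ or $\diag(1,t)$. Multiplying the $t$--eigenline by any unit complex number therefore gives an element of $\mathcal G$ that preserves $U$. So the whole circle fixes $[U]$.

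Now suppose that $U$ is also flat. Let $\alpha$ and $\beta$ be the holonomies of the eigenlines for $t$ and $1$. Restricting to the component of $Y$ that contains $v$ gives $\alpha|_G=\chi|_G$ and $\beta|_G=1$. If $g$ were $\diag(1,t)$ on another component, we would get $\alpha|_G=1$, contrary to (i). Hence $g=\diag(t,1)$ on all of $Y$. Diagonalizing $g$ at the remaining vertices moves $U$, by an element of $\mathcal G_0$, to a $T$--valued connection.

Conversely, each such pair $(\alpha,\beta)$ is the holonomy of a $T$--valued flat connection in $\mathcal A$. This connection is unique up to $T$--valued elements of $\mathcal G_0$, and distinct pairs give distinct points of $\mathcal B$. There are $[H_1(V):G]^2$ pairs.
\end{proof}

At the fixed zero $\rho$ labeled by $(\alpha,\beta)$, we have $\g_\rho=\ft\oplus\C_{\alpha\bar\beta}$. The circle acts on the two summands with weights zero and one. The spaces $T_\rho\mathcal B$ and $\mathcal E_\rho$ split accordingly. By \eqref{eq:variation}, the derivative of $s$ at $\rho$ is $a\mapsto d_\rho a\bmod\Lambda^-_\rho$.

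\begin{lem}\label{lem:index}
The derivative of $s$ at $\rho$ is an isomorphism between the summands of weight zero. For the summands of weight one, the complex dimension of the target minus that of the domain is
\[
n(\rho)=\tfrac12\bigl(e(V)+\sigma_{\alpha\bar\beta}(V)+\eta\bigr).
\]
\end{lem}

\begin{proof}
In weight zero, the domain consists of the $\ft$--valued $1$--cochains on $X$ that are closed on $Y$, modulo coboundaries. Since $b_1(V)=0$, the map $d_\rho$ identifies this space with the space of relative $2$--cocycles that are exact on $X$. By duality, the latter is the radical of $q_\rho$ on $Z^2$. It meets $\Lambda^-_\rho$ trivially by Proposition~\ref{prp:asd}(b). Since $b^+(V)=0$, its dimension is $\dim Z^2-b^-$. This is the dimension of the target, by Proposition~\ref{prp:asd}(c), so the derivative is an isomorphism.

In weight one, take coefficients in $\C_{\alpha\bar\beta}$ and use complex dimensions. The domain is $C^1/d_\rho C^0$, of dimension $h^1_{\rel}+\dim d_\rho C^1$. The target has dimension $\dim Z^2-b^-$. We have $h^0=h^0_Y=0$ and $h^1_Y=\eta$. By \eqref{eq:euler}, the difference of dimensions is
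\[
h^2_{\rel}-h^1_{\rel}-b^-=e+h^1-b^- .
\]
By \eqref{eq:rank}, $2h^1=b^++b^--e+\eta$. Substituting this gives the formula.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:fixed}, some integer $n$ occurs as $n(\rho)$ for an odd number of fixed zeros $\rho$. It suffices to prove that $n\ge0$, since we may then take $\chi'=\alpha\bar\beta$ for one of these zeros. Suppose instead that $n=-m$ with $m\ge1$.

Keep only those components of $\mathcal U$ on which $\dim\mathcal U-\rk\mathcal E=2m$. By Lemma~\ref{lem:index}, the fixed zeros that remain are exactly those with $n(\rho)=n$.

Near each of them, choose an equivariant chart and an equivariant trivialization of $\mathcal E$. The weight one part of the derivative of $s$ is a complex linear map $\C^{k+m}\to\C^k$. Make it surjective by adding to $s$ a complex linear map of the weight one coordinates, multiplied by an invariant cutoff function. This does not change $s$ on the fixed set. By Lemma~\ref{lem:index}, the new section is transverse to zero near each fixed zero. Its zero set there is equivariantly diffeomorphic to a ball in $\C^m$ with the scalar action.

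All other zeros lie in the free part of the action. A further compactly supported perturbation, made on the quotient of the free part, makes the section transverse everywhere. Its zero set is then a closed $2m$--manifold with a circle action. The action is free except at an odd number of isolated fixed points, each modeled on $\C^m$.

Remove invariant balls around the fixed points and divide by the circle. The result is a compact $(2m-1)$--manifold $M$ whose boundary consists of an odd number of copies of $\CP^{m-1}$. It carries a circle bundle that restricts to the Hopf bundle on each copy. Let $w\in H^2(M;\Z/2)$ be the mod $2$ Euler class of this bundle. Then $w^{m-1}[\partial M]=1$. This is impossible, because $[\partial M]$ vanishes in $H_{2m-2}(M;\Z/2)$.
\end{proof}

\section{Applications to minimal genus and homology cobordism}

We use the $G$--signature theorem for semifree actions of finite cyclic groups on closed topological $4$--manifolds. It holds in its usual form when the action is linear on a normal vector bundle of the fixed set~\cite[\S14B]{Wall}.

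\subsection{Locally flat surfaces}

Let $\Sigma\subset N$ be a connected oriented locally flat surface representing a nonzero class $x$ of divisibility $d$, where $H_1(N)=0$. The surface has a normal vector bundle~\cite[\S9.3]{FQ}, and we let $V$ be its exterior. The exact sequence of $(N,V)$ shows that $H_1(V)=\Z/d$, generated by a meridian. For $0<j<d$, let $\chi_j$ be the character sending the meridian to $e^{2\pi ij/d}$. Applied to the $d$--fold branched cover, the $G$--signature theorem gives Rochlin's formula~\cite{Rochlin} (see also~\cite{CG78,LW}):
\begin{equation}\label{eq:rochlin}
\sigma_{\chi_j}(V)=\sigma(N)-\frac{2j(d-j)}{d^2}\,x\cdot x .
\end{equation}
With this formula in hand, we can prove the first theorem of the introduction.

\begin{restate}{Theorem~\ref{thm:genus}}
Let $N$ be a closed connected oriented topological $4$--manifold with $H_1(N;\Z)=0$ and $b^+(N)=1$. If $x\in H_2(N;\Z)$ has divisibility $d$ and $x\cdot x>0$, then
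\[
g_N(x)\ \ge\ \Bigl\lfloor \frac{d^2}{4}\Bigr\rfloor\frac{x\cdot x}{d^2}-1 .
\]
Equality holds if $N$ is simply connected and the right-hand side is positive. In particular, Conjecture~\ref{conj:thom} is true.
\end{restate}

\begin{proof}
There is nothing to prove if $d=1$, so let $d\ge2$. Let $\Sigma$ be a surface of genus $g$ representing $x$, with exterior $V$. We check the hypotheses of Theorem~\ref{thm:main} for $\chi=\chi_j$.

We have $b_1(V)=0$. The image of $H_2(V)$ in $H_2(N)$ is orthogonal to $x$, and $x^\perp$ is negative definite, so $b^+(V)=0$. The boundary $\partial V$ is a circle bundle over $\Sigma$ with nonzero Euler number. The torsion of its first homology is generated by the fiber, which is a meridian. Thus (i) holds with $G=H_1(V)$, and necessarily $\chi'=\chi_j$. A character that is nontrivial on the fiber has vanishing cohomology on the fiber, and hence on $\partial V$. Thus (ii) holds with $\eta=0$.

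Since $e(V)=b_2(N)+2g$ and $b_2(N)+\sigma(N)=2$, Theorem~\ref{thm:main} and \eqref{eq:rochlin} give
\begin{equation}\label{eq:bound}
2+2g-\frac{2j(d-j)}{d^2}\,x\cdot x\ \ge\ 0 .
\end{equation}
For $j=\lfloor d/2\rfloor$ we have $j(d-j)=\lfloor d^2/4\rfloor$, which proves the lower bound.

Now suppose that $N$ is simply connected and that the bound is a positive integer $g$. Then \eqref{eq:bound} holds for all $0\le j<d$. Also, the quantity inside the absolute value in \eqref{eq:LW} is at most $\sigma(N)\le b_2(N)$. Together these two facts give \eqref{eq:LW}, so the theorem of Lee and Wilczy\'nski provides a surface of genus $g$.

In $\CP^2$ we have $x\cdot x=d^2$, and the bound is positive for $d\ge3$. For $d=2$ it is attained by a conic.
\end{proof}

\subsection{Lens spaces and Casson--Gordon invariants}

We turn to Question~\ref{ques:lens}. Theorem~\ref{thm:main} shows that all twisted signatures of the cobordism vanish. It is classical that these signatures distinguish lens spaces~\cite{AB}, and we include the short argument in dimension three.

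\begin{restate}{Theorem~\ref{thm:lens}}
Two oriented lens spaces are topologically homology cobordant if and only if they are orientation-preservingly homeomorphic.
\end{restate}

\begin{proof}
Let $W$ be a topological homology cobordism between lens spaces $L$ and $L'$, with $H_1(W)=\Z/p$. We may assume that $p\ge3$, since otherwise there is only one oriented lens space of order $p$.

Let $\chi$ be a nontrivial character of $H_1(W)$. Then Theorem~\ref{thm:main} applies with $G=H_1(W)$. Here $\eta=0$, because the boundary components have finite fundamental group. Since $e(W)=0$, we obtain $\sigma_\chi(W)\ge0$. The same argument applies to $-W$, so $\sigma_\chi(W)=0$. The untwisted signature also vanishes.

The $p$--fold cyclic cover of $W$ is bounded by two $3$--spheres. Identify them with the unit sphere in $\C^2$, using the orientations of $L$ and $L'$. A generator of the deck group then acts on them by $(\zeta^a,\zeta^b)$ and $(\zeta^{a'},\zeta^{b'})$, where $\zeta=e^{2\pi i/p}$ and $a,b,a',b'$ are units modulo $p$. Cap off both spheres with balls. The equivariant signature of the resulting closed manifold is zero, by the previous paragraph. Put $f(z)=(1+z)/(1-z)$. The $G$--signature theorem gives
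\begin{equation}\label{eq:cot}
f(t^a)f(t^b)=f(t^{a'})f(t^{b'})\qquad\text{whenever } t^p=1,\ t\ne1 .
\end{equation}
Clearing denominators turns this into
\[
(t^a+t^b)(1+t^{a'+b'})=(t^{a'}+t^{b'})(1+t^{a+b}).
\]
This equation also holds at $t=1$, so it holds in $\Z[t]/(t^p-1)$. The monomial $t^a$ must therefore occur on the right. After possibly interchanging $a'$ and $b'$, we get $a\equiv a'$ or $b\equiv-b'$ modulo $p$.

Now take $t=\zeta$ in \eqref{eq:cot}. No factor vanishes, since $p\ge3$. The function $f$ is injective and satisfies $f(z^{-1})=-f(z)$. Canceling one factor gives $(a',b')\equiv\pm(a,b)$. Hence $L$ and $L'$ are orientation-preservingly homeomorphic. The converse is clear.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:embed}]
Zeeman~\cite{Zeeman} showed that a punctured lens space $L$ of odd order embeds smoothly in $S^4$. The boundary of a regular neighborhood is $L\mathbin{\#}-L$.

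Conversely, suppose that $Y=L\mathbin{\#}L'$ splits $S^4$ into two pieces $A$ and $A'$. By Mayer--Vietoris and Alexander duality, both are rational homology balls, $H_1(A)\cong H_1(A')$, and the inclusions induce an isomorphism $H_1(Y)\cong H_1(A)\oplus H_1(A')$. It follows that $L$ and $L'$ have the same order $p$. Moreover, $H_1(Y)$ is the direct sum of the kernels $K$ and $K'$ of the two inclusion maps. Each kernel is cyclic of order $p$ and isotropic for the linking form $\lambda$.

On $H_1(L)\oplus H_1(L')$, the form $\lambda$ is diagonal with entries $q/p$ and $q'/p$, where $q$ and $q'$ are units modulo $p$. If $y\in K$ and $y'\in K'$, then $\lambda(y+y',y+y')=2\lambda(y,y')$. So $q/p$ is a multiple of $2/p$ modulo $\Z$, and $p$ must be odd.

Let $(u,u')$ generate $K$. No prime factor of $p$ divides both $u$ and $u'$. Since $qu^2+q'u'^2\equiv0\pmod p$, both are units. Hence $H_1(L)$ and $H_1(L')$ each map isomorphically to $H_1(A)$.

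Attach a $3$--handle to $A$ along the connected sum sphere. The result $W$ has boundary $L\sqcup L'$, and it satisfies $e(W)=0$ and $H_1(W,L)=H_1(W,L')=0$. By duality, $H_3(W,L)=H_4(W,L)=0$ and $H_2(W,L)$ is free. Its rank is $e(W)=0$. The same holds for $L'$, so $W$ is a homology cobordism. Theorem~\ref{thm:lens} gives $L'\cong-L$.
\end{proof}

Finally, let $Y=\partial V$, and let $\chi$ be a character of $H_1(Y)$ with an extension $\chi'$ of finite order to $H_1(V)$. Up to a sign convention, the Casson--Gordon invariant is $\sigma(Y,\chi)=\sigma_{\chi'}(V)-\sigma(V)$. By additivity of signatures and the $G$--signature theorem for free actions, it is independent of the topological manifold $V$ and of $\chi'$.

\begin{restate}{Theorem~\ref{thm:CG}}
Let $V$ be a compact topological $4$--manifold with the $\Z/2$--homology of a point, and let $Y=\partial V$. For every character $\chi$ of $H_1(Y)$ that extends to $H_1(V)$,
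\[
|\sigma(Y,\chi)|\le 1+\dim H^1(Y;\C_\chi).
\]
\end{restate}

\begin{proof}
The invariant vanishes for the trivial character, so assume that $\chi$ is nontrivial. The manifold $V$ is a rational homology ball with $e(V)=1$, and $H_1(V)$ has odd order. Its boundary is a connected rational homology sphere. Thus (i) holds with $G$ the image of $H_1(Y)$, and (ii) holds with $\eta=\dim H^1(Y;\C_\chi)$.

The character $\chi'$ provided by Theorem~\ref{thm:main} restricts to $\chi$ on $Y$. Therefore $1+\sigma(Y,\chi)+\eta\ge0$. Reversing the orientation of $V$ gives $1-\sigma(Y,\chi)+\eta\ge0$.
\end{proof}

\begin{thebibliography}{DISST22}
\small
\setlength{\itemsep}{0pt}

\bibitem[AB68]{AB} M.~F. Atiyah and R.~Bott, \emph{A Lefschetz fixed point formula for elliptic complexes. II. Applications}, Ann. of Math. 88 (1968).

\bibitem[BJ17]{BJ} D.~Borisov and D.~Joyce, \emph{Virtual fundamental classes for moduli spaces of sheaves on Calabi--Yau four-folds}, Geom. Topol. 21 (2017).

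\bibitem[CG78]{CG78} A.~J. Casson and C.~McA. Gordon, \emph{On slice knots in dimension three}, Proc. Sympos. Pure Math. 32, Part 2 (1978).

\bibitem[CG86]{CG86} A.~J. Casson and C.~McA. Gordon, \emph{Cobordism of classical knots}, in \`A la recherche de la topologie perdue, Progr. Math. 62 (1986).

\bibitem[CR88]{CR} S.~Cappell and D.~Ruberman, \emph{Imbeddings and homology cobordisms of lens spaces}, Comment. Math. Helv. 63 (1988).

\bibitem[DISST22]{DISST} A.~Daemi, H.~Imori, K.~Sato, C.~Scaduto, and M.~Taniguchi, \emph{Instantons, special cycles, and knot concordance}, arXiv:2209.05400.

\bibitem[Don83]{Donaldson} S.~K. Donaldson, \emph{An application of gauge theory to four-dimensional topology}, J. Differential Geom. 18 (1983).

\bibitem[FQ90]{FQ} M.~H. Freedman and F.~Quinn, \emph{Topology of 4-manifolds}, Princeton University Press, 1990.

\bibitem[FS87]{FS} R.~Fintushel and R.~J. Stern, \emph{Rational homology cobordisms of spherical space forms}, Topology 26 (1987).

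\bibitem[GL83]{GL} P.~M. Gilmer and C.~Livingston, \emph{On embedding 3-manifolds in 4-space}, Topology 22 (1983).

\bibitem[HS71]{HS} W.~C. Hsiang and R.~H. Szczarba, \emph{On embedding surfaces in four-manifolds}, Proc. Sympos. Pure Math. 22 (1971).

\bibitem[IPT26]{IPT} H.~Imori, J.~Park, and M.~Taniguchi, \emph{Unknotting number, ribbon concordance, and singular instantons}, arXiv preprint, July 2026.

\bibitem[KM93]{KM93} P.~B. Kronheimer and T.~S. Mrowka, \emph{Gauge theory for embedded surfaces. I}, Topology 32 (1993).

\bibitem[KM94]{KM94} P.~B. Kronheimer and T.~S. Mrowka, \emph{The genus of embedded surfaces in the projective plane}, Math. Res. Lett. 1 (1994).

\bibitem[LW97]{LW} R.~Lee and D.~M. Wilczy\'nski, \emph{Representing homology classes by locally flat surfaces of minimum genus}, Amer. J. Math. 119 (1997).

\bibitem[Mat88]{Matic} G.~Mati\'c, \emph{$SO(3)$-connections and rational homology cobordisms}, J. Differential Geom. 28 (1988).

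\bibitem[Mil18]{Miller} A.~N. Miller, \emph{A note on the topological sliceness of some 2-bridge knots}, Math. Proc. Cambridge Philos. Soc. 164 (2018).

\bibitem[Mil68]{Milnor} J.~Milnor, \emph{Singular points of complex hypersurfaces}, Ann. of Math. Studies 61, 1968.

\bibitem[OT23]{OT} J.~Oh and R.~P. Thomas, \emph{Counting sheaves on Calabi--Yau 4-folds, I}, Duke Math. J. 172 (2023).

\bibitem[Roc71]{Rochlin} V.~A. Rochlin, \emph{Two-dimensional submanifolds of four-dimensional manifolds}, Funct. Anal. Appl. 5 (1971).

\bibitem[Rub88]{Ruberman} D.~Ruberman, \emph{Rational homology cobordisms of rational space forms}, Topology 27 (1988).

\bibitem[Rud84]{Rudolph} L.~Rudolph, \emph{Some topologically locally-flat surfaces in the complex projective plane}, Comment. Math. Helv. 59 (1984).

\bibitem[Wal99]{Wall} C.~T.~C. Wall, \emph{Surgery on compact manifolds}, second edition, American Mathematical Society, 1999.

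\bibitem[Wes77]{West} J.~E. West, \emph{Mapping Hilbert cube manifolds to ANR's: a solution of a conjecture of Borsuk}, Ann. of Math. 106 (1977).

\bibitem[Zee65]{Zeeman} E.~C. Zeeman, \emph{Twisting spun knots}, Trans. Amer. Math. Soc. 115 (1965).

\end{thebibliography}

\end{document}
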